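\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ovl}{\overline}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title{On double cosets of root stabilisers and residual finiteness of virtual braid groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Classical braid groups are residually finite, and it has been an open problem whether the same is true of virtual braid groups. We prove that every virtual braid group is residually finite and, in fact, virtually residually $p$ for each prime $p$. The same conclusion is obtained for a family of Artin groups which includes all the triangle-free ones. To construct the finite quotients, we use double cosets of root stabilisers to control the intersections of walls in finite quotients of a Coxeter group.
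\end{abstract}

\maketitle

\section{Introduction}
A group is \emph{residually finite} if each of its non-trivial elements survives in a finite quotient, and \emph{residually $p$} if these quotients can be chosen to be $p$-groups. A subset of a group is \emph{separable} if it is closed in the profinite topology.

The \emph{virtual braid group} $VB_n$ comes from Kauffman's virtual knot theory \cite{Kau}. It is generated by $\sigma_1,\dots,\sigma_{n-1}$, satisfying the relations of the braid group $B_n$, and $\tau_1,\dots,\tau_{n-1}$, satisfying the Coxeter relations of the symmetric group $S_n$, subject to
\[
\sigma_i\tau_j=\tau_j\sigma_i \ \text{ for } |i-j|\geqslant 2, \qquad \tau_i\tau_{i+1}\sigma_i=\sigma_{i+1}\tau_i\tau_{i+1}.
\]
Residual finiteness of $B_n$ follows from its faithful action on a free group. The corresponding action of $VB_n$ factors through the welded braid group \cite{FRR}, which is a proper quotient for $n\geqslant 3$.

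Some of the usual consequences of residual finiteness have been established for $VB_n$ by other means. The word problem was solved by Godelle and Paris \cite{GP} (see also \cite{BCP}), and Bellingeri and Paris \cite{BP} showed that $VB_n$ is Hopfian for $n\geqslant 5$. Residual finiteness of $VB_3$ follows from the work of Bardakov, Mikhailov, Vershinin and Wu \cite{BMVW}. As far as we know, the problem has remained open for every $n \geqslant 4$. Our main result settles it.

\begin{thm}\label{thm:VB}
For every $n\geqslant 2$ and every prime $p$, the group $VB_n$ has a residually $p$ subgroup of finite index. In particular, $VB_n$ is residually finite. Moreover, $B_n$ is separable in $VB_n$.
\end{thm}

This is really a statement about Artin groups. Let $(W,S)$ be a Coxeter system, with $S$ finite and with labels $m_{st}$. Its \emph{Artin group} is
\[
A=\langle \sigma_s,\ s\in S \mid \underbrace{\sigma_s\sigma_t\sigma_s\cdots}_{m_{st}}=\underbrace{\sigma_t\sigma_s\sigma_t\cdots}_{m_{st}} \ \text{ whenever } s \neq t,\ m_{st}<\infty\rangle .
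\]
For $X\subseteq S$, the \emph{standard parabolic subgroup} $A_X=\langle\sigma_x \mid x\in X\rangle$ is the Artin group of $(W_X,X)$, by van der Lek's theorem \cite{vdL}. The subset $X$ is \emph{free of infinity} if all its labels are finite, and \emph{irreducible} if its Coxeter diagram is connected.

\begin{thm}\label{thm:Artin}
Suppose that $m_{st}\in\{2,3,\infty\}$ for all distinct $s,t \in S$, and that every irreducible subset of $S$ which is free of infinity has type $\mathsf A_k$, $k\geqslant 1$, or $\widetilde{\mathsf A}_k$, $k\geqslant 2$. Then $A$ is virtually residually $p$ for every prime $p$, and all its standard parabolic subgroups are separable.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:VB}]
Let $KB_n$ be the kernel of the map $VB_n\to S_n$ that kills the $\sigma_i$. By a result of Rabenda (see \cite{BCP}), it has generators $\delta_{ij}$, $1\leqslant i\neq j\leqslant n$, where $\delta_{i,i+1}=\sigma_i$, and defining relations
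\[
\delta_{ij}\delta_{kl}=\delta_{kl}\delta_{ij}, \qquad \delta_{ij}\delta_{jk}\delta_{ij}=\delta_{jk}\delta_{ij}\delta_{jk},
\]
in which different letters denote different indices. Thus $KB_n$ is an Artin group and $B_n$ is a standard parabolic subgroup of it. View $\delta_{ij}$ as an arrow from $i$ to $j$. In a subset free of infinity no two arrows share a head, share a tail or are opposite, so the arrows form disjoint directed paths and directed cycles of length at least $3$. These give the types $\mathsf A_k$ and $\widetilde{\mathsf A}_k$, as was observed in \cite{GP}. Since $KB_n$ has finite index in $VB_n$, the claims follow from Theorem~\ref{thm:Artin}.
\end{proof}

Theorem~\ref{thm:Artin} is obtained by combining Proposition~\ref{prop:visible-rf}, which reduces it to a property that we call visibility, with Propositions~\ref{prop:reduction} and~\ref{prop:typeA}, which verify this property. We map $A$ to a group $\Pi\rtimes W$, where $\Pi$ has one generator for each root of $W$ and one relation for each intersection of walls, suitably oriented. A finite quotient of $\Pi$ involving only finitely many roots can then be repeated periodically along a finite index subgroup of $W$, provided that the periodic family of walls has no unexpected intersections.

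A similar issue was studied by Minasyan \cite[Proposition~3.1]{Min}, who showed that unexpected intersections in finite quotients are governed by double cosets. For subgroups $H,K$ of a group he proved that $(H\cap L)K$ is separable for all finite index subgroups $L\supseteq H\cap K$ if and only if $HK$ is separable and every finite index normal subgroup $M$ contains another one, $N$, with
\begin{equation}\label{eq:Min}
HN\cap KN\subseteq (H\cap K)M .
\end{equation}
Our condition for stabilisers of roots resembles \eqref{eq:Min}, but allows no loss between $N$ and $M$. Congruence conditions on the Tits form were used to control walls by Haglund and Wise \cite{HW}. The group $\Pi\rtimes W$ is the virtual Artin group of Bellingeri, Paris and Thiel \cite{BPT}. So, to prove Theorem~\ref{thm:VB}, we pass to the virtual version of a group which is already commensurable with $VB_n$.

Residual finiteness of general Artin groups is also an open problem. It is known in spherical type \cite{CW,Digne}, for even Artin groups of FC type \cite{BMP}, for Artin groups defined by forests \cite{BJP} and for several two-dimensional families \cite{Jan}. Recall that $A$ has \emph{FC type} if $W_X$ is finite whenever $X$ is free of infinity, and that $A$ is \emph{triangle-free} if no three-element subset of $S$ is free of infinity. The next corollary allows arbitrary labels.

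\begin{cor}\label{cor:FC}
Let $A$ be an Artin group of FC type in which every irreducible subset that is free of infinity has type $\mathsf A_k$ or $\mathsf I_2(m)$. Then $A$ is virtually residually $p$ for every prime $p$. In particular, every triangle-free Artin group is residually finite.
\end{cor}

\begin{proof}
We use Crisp's unfolding construction \cite{Crisp}. Choose a positive integer $q$ divisible by $m_{st}-1$ for every finite label $m_{st}$ with $s\neq t$, and replace each $s\in S$ by a set $S_s$ of $q$ commuting generators. If $m_{st}=\infty$, let all labels between $S_s$ and $S_t$ be $\infty$. If $m_{st}=m<\infty$, let the Coxeter diagram on $S_s\cup S_t$ be a disjoint union of copies of $\mathsf A_{m-1}$, with vertices lying alternately in $S_s$ and $S_t$. This is possible because two such paths with opposite colourings use $m-1$ vertices of each set.

A subset of type $\mathsf A_k$ unfolds to copies of $\mathsf A_k$, and one of type $\mathsf I_2(m)$ unfolds to copies of $\mathsf A_{m-1}$. So the resulting Artin group $A'$ has FC type and satisfies the assumptions of Theorem~\ref{thm:Artin}. Since $\mathsf A_{m-1}$ has Coxeter number $m$, the map $\sigma_s\mapsto\prod_{u\in S_s}\sigma_u$ is an LCM-homomorphism $A\to A'$. Godelle \cite{God} proved that LCM-homomorphisms between Artin groups of FC type are injective, and the corollary follows.
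\end{proof}

We do not obtain residual finiteness for all Artin groups of FC type. Section~\ref{sec:example} contains an example showing where our argument uses the restriction on the labels.

\section{A restatement of the problem in terms of roots}\label{sec:roots}
In Sections~\ref{sec:roots}--\ref{sec:visible} we fix a prime $p$ and assume that $m_{st}\in\{2,3,\infty\}$ for all distinct $s,t\in S$.

\subsection{Roots and fans}
Let $\Lambda$ be the free abelian group with basis $\{\alpha_s \mid s\in S\}$. Equip it with the symmetric bilinear form for which $\pr{\alpha_s}{\alpha_s}=2$, and $\pr{\alpha_s}{\alpha_t}$ is $0$, $-1$ or $-2$ when $m_{st}$ is $2$, $3$ or $\infty$ respectively. The group $W$ acts faithfully on $\Lambda$, preserving this form. The set of \emph{roots} is $\Phi=\{w\alpha_s \mid w \in W,\ s\in S\}$, and the reflection $r_\beta\in W$ in a root $\beta$ is given by $r_\beta(v)=v-\pr{v}{\beta}\beta$.

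For $X\subseteq S$, let $\Lambda_X$ be the span of $\{\alpha_x \mid x\in X\}$ and let $\Phi_X$ be the root system of $W_X$. We will use the following standard facts (see \cite[Chapter~5]{Hum}).
\begin{itemize}
\item[(R1)] $\Phi_X=\Phi\cap \Lambda_X=\{\beta\in\Phi \mid r_\beta\in W_X\}$.
\item[(R2)] $W_X$ is the stabiliser of the linear form on $\Lambda$ which sends $\alpha_s$ to $0$ for $s\in X$ and to $1$ for $s\notin X$.
\item[(R3)] Each coset $W_Xw$ contains a unique \emph{$X$-reduced} element, i.e., an element $d$ such that $d^{-1}\alpha_x$ is positive for all $x\in X$. Each $s\in S$ permutes the positive roots other than $\alpha_s$.
\end{itemize}

\begin{defn}
A \emph{fan} is either a pair of roots $(\beta,\gamma)$ with $\pr{\beta}{\gamma}=0$, or a triple of roots $(\beta,\beta+\gamma,\gamma)$ with $\pr{\beta}{\gamma}=-1$. A subset $F\subseteq\Phi$ is \emph{full} if every fan with at least two members in $F$ is contained in $F$.
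\end{defn}

The reflections in the members of a fan generate a group of order $4$ or $6$. In a fan $(\beta_1,\beta_2,\beta_3)$ we have $\pr{\beta_1}{\beta_2}=\pr{\beta_2}{\beta_3}=1$, $\pr{\beta_1}{\beta_3}=-1$ and
\begin{equation}\label{eq:third}
\beta_3=r_{\beta_1}(\beta_2), \qquad \beta_1=r_{\beta_3}(\beta_2), \qquad \beta_2=r_{\beta_1}(\beta_3).
\end{equation}
Conversely, any two roots with the appropriate product can be placed in two prescribed positions and completed to a fan by means of \eqref{eq:third}. Intersections of full sets are full, and (R1) shows that $w\Phi_X$ is full for all $w\in W$ and $X\subseteq S$.

\subsection{The virtual Artin group}
Define
\[
\Pi=\langle \zeta_\beta,\ \beta\in\Phi \mid \zeta_{\beta_1}\cdots\zeta_{\beta_m}=\zeta_{\beta_m}\cdots\zeta_{\beta_1} \ \text{ for every fan } (\beta_1,\dots,\beta_m)\rangle .
\]
The group $W$ acts on $\Pi$ by $w\zeta_\beta w^{-1}=\zeta_{w\beta}$, and we set $G=\Pi\rtimes W$. Up to notation, these are the pure virtual Artin group and the virtual Artin group of \cite{BPT}, but we will need only the above presentation.

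The relations coming from the fans $(\alpha_s,\alpha_t)$ and $(\alpha_s,\alpha_s+\alpha_t,\alpha_t)$ show that there is a homomorphism
\[
\iota:A\to G, \qquad \iota(\sigma_s)=\zeta_{\alpha_s}s .
\]
It sends the kernel $P$ of the natural map $A\to W$ into $\Pi$.

\begin{rem}\label{rem:retraction}
The relation of a fan holds trivially if all but at most one of its generators are replaced by $1$. Hence, for every full set $F$, there is a retraction $\rho_F$ of $\Pi$ onto $\Pi(F)=\langle\zeta_\beta \mid \beta\in F\rangle$ which kills all $\zeta_\beta$ with $\beta\notin F$. For the same reason, $\Pi(\Phi_X)$ is the group $\Pi$ associated with the Coxeter system $(W_X,X)$. We write $\rho_X$ for $\rho_{\Phi_X}$.
\end{rem}

The next lemma is a version of the retraction onto a parabolic subgroup studied in \cite{GP,ChP}.

\begin{lem}\label{lem:parabolic}
Let $a\in A$ and suppose that $\iota(a)=\xi w$, where $\xi\in\Pi$ and $w\in W_X$. Then $\rho_X(\xi)w\in\iota(A_X)$.
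\end{lem}

\begin{proof}
Write an arbitrary $g\in G$ as $g=\eta ud$, with $\eta\in\Pi$, $u\in W_X$ and $d$ being $X$-reduced, and put $\kappa(g)=\rho_X(\eta)u$. For $s\in S$ we have $g\,\iota(\sigma_s)=\eta\,\zeta_{ud\alpha_s}\,uds$.

If $d\alpha_s=\alpha_x$ for some $x\in X$, then $ds=xd$, and so
\[
\kappa(g\,\iota(\sigma_s))=\rho_X(\eta)\,\zeta_{u\alpha_x}\,ux=\kappa(g)\,\iota(\sigma_x).
\]
Otherwise, $ds$ is $X$-reduced by (R3). Then $ds=r_{d\alpha_s}d$ does not belong to $W_Xd$, whence $d\alpha_s\notin\Phi_X$ and $\kappa(g\,\iota(\sigma_s))=\kappa(g)$. In both cases the coset $\kappa(g)\iota(A_X)$ is unchanged when $g$ is multiplied on the right by $\iota(\sigma_s)$. Therefore $\kappa(\iota(a))\in\kappa(1)\iota(A_X)=\iota(A_X)$.
\end{proof}

\subsection{Visibility}
The \emph{support} of a homomorphism $f$, defined on $\Pi$, is the set $\{\beta\in\Phi \mid f(\zeta_\beta)\neq 1\}$. Let $R$ be the intersection of the kernels of all homomorphisms with finite support from $\Pi$ to finite $p$-groups. Any finitely many elements of $\Pi\setminus R$ survive under a single homomorphism of this kind, as we can take direct products.

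The subgroup $R$ is $W$-invariant, and $\rho_F(R)\subseteq R$ for every full set $F$. Set $\ovl\Pi=\Pi/R$ and $\ovl G=G/R=\ovl\Pi\rtimes W$. We denote the image of $\Pi(F)$ in $\ovl\Pi$ by $\ovl\Pi(F)$, and we write $\ovl G_X=\ovl\Pi(\Phi_X)W_X$. Let $\ovl\iota:A\to\ovl G$ be the map induced by $\iota$.

\begin{defn}
A subset $X\subseteq S$ is \emph{visible} if $\ovl\iota$ is injective on $A_X$.
\end{defn}

Homomorphisms with finite support can be restricted to $\Pi(\Phi_X)$, and can be extended from it using $\rho_X$. So $\ovl G_X$ is the group $\ovl G$ associated with $(W_X,X)$, and the visibility of $X$ depends only on this Coxeter system. Lemma~\ref{lem:parabolic} shows that
\begin{equation}\label{eq:preimage}
\text{if $S$ is visible, then } \ovl\iota^{\,-1}(\ovl G_X)=A_X \text{ for every } X\subseteq S .
\end{equation}

\section{Controlling intersections of walls using double cosets}\label{sec:cosets}
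For $k\geqslant 1$, let $N_k$ be the kernel of the action of $W$ on $\Lambda/p^k\Lambda$. These are normal subgroups of finite index in $W$, their intersection is trivial, and each $N_1/N_k$ is a $p$-group.

\begin{defn}
Let $N\lhd W$. A finite set $F\subseteq\Phi$ is \emph{tractable modulo $N$} if the following two conditions hold:
\begin{itemize}
\item[(T1)] distinct roots from $F$ lie in distinct $N$-orbits;
\item[(T2)] for every fan $(\beta_1,\dots,\beta_m)$ with at least two members in $NF$ there is a fan $(\beta'_1,\dots,\beta'_m)$ such that $\beta_i\in N\beta_i'$ for all $i$, and $\beta_i'\in F$ whenever $\beta_i\in NF$.
\end{itemize}
\end{defn}

Condition (T2) says that the walls of $NF$ meet only in the ways already seen in $F$. To compare it with \eqref{eq:Min}, let $H$ and $K$ be the stabilisers of two members $\beta,\gamma$ of a fan. An element of $W$ sends these roots into $Ng_1\beta$ and $Ng_2\gamma$ precisely when it lies in $g_1HN\cap g_2KN$. This intersection is non-empty if and only if $g_1^{-1}g_2\in HKN$. The next lemma concerns unions of double cosets.

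\begin{lem}\label{lem:cosets}
Let $\beta,\gamma\in\Phi$ have stabilisers $H,K\leqslant W$, and let $c\in\Z$. Then
\[
D_c(\beta,\gamma)=\{w\in W \mid \pr{\beta}{w\gamma}=c\}
\]
is a separable union of double cosets $HwK$. More precisely, if $w\notin D_c(\beta,\gamma)$, then $wN_k$ is disjoint from $D_c(\beta,\gamma)$ for all sufficiently large $k$.
\end{lem}

\begin{proof}
The integer $\pr{\beta}{w\gamma}$ depends only on $HwK$, and its residue modulo $p^k$ depends only on $wN_k$. It suffices to take $p^k>|\pr{\beta}{w\gamma}-c|$.
\end{proof}

\begin{prop}\label{prop:tractable}
Every finite set $F\subseteq\Phi$ is tractable modulo $N_k$ for all sufficiently large $k$.
\end{prop}

\begin{proof}
Let $F^+=F\cup\{r_\beta(\gamma) \mid \beta,\gamma\in F\}$. Take $k$ so large that distinct elements of $F^+$ are distinct modulo $p^k\Lambda$, and write $N=N_k$. Then the roots of $F^+$ lie in distinct $N$-orbits, which gives (T1). By Lemma~\ref{lem:cosets}, we can also assume that for all $\beta,\gamma\in F$ and $c\in\{0,\pm1\}$,
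\begin{equation}\label{eq:sep}
N\cap D_c(\beta,\gamma)\neq\emptyset \quad\Longrightarrow\quad \pr{\beta}{\gamma}=c .
\end{equation}

Consider a fan $(\beta_1,\dots,\beta_m)$ in which $\beta_i=n_1\beta$ and $\beta_j=n_2\gamma$, where $i\neq j$, $\beta,\gamma\in F$ and $n_1,n_2\in N$. Put $c=\pr{\beta_i}{\beta_j}$. Then $n_1^{-1}n_2\in D_c(\beta,\gamma)$, so $\pr{\beta}{\gamma}=c$ by \eqref{eq:sep}. Hence there is a fan $(\beta_1',\dots,\beta_m')$ with $\beta_i'=\beta$ and $\beta_j'=\gamma$. If $m=2$, we are done.

Suppose that $m=3$ and let $l$ be the remaining index. After interchanging $i$ and $j$ if necessary, \eqref{eq:third} gives $\beta_l=r_{\beta_i}(\beta_j)$ and $\beta_l'=r_\beta(\gamma)\in F^+$. Since $N$ is normal,
\[
\beta_l=n_1r_\beta n_1^{-1}n_2\gamma\in Nr_\beta\gamma=N\beta_l' .
\]
If $\beta_l\in NF$, then $\beta_l'\in F^+$ is in the $N$-orbit of a root from $F$, and so it equals that root. Thus (T2) holds.
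\end{proof}

\begin{cor}\label{cor:extension}
Let $f:\Pi\to Q$ be a homomorphism whose support is contained in a finite set $F$, and suppose that $F$ is tractable modulo $N\lhd W$. Then there is a homomorphism $\widetilde f:\Pi N\to Q$ such that $\widetilde f(N)=\{1\}$,
\[
\widetilde f(\zeta_{n\beta})=f(\zeta_\beta)\ \text{ for } n\in N,\ \beta\in F, \qquad \widetilde f(\zeta_\gamma)=1\ \text{ for } \gamma\notin NF .
\]
\end{cor}

\begin{proof}
By (T1), the values $\widetilde f(\zeta_\gamma)$ are well defined. The relation of a fan with at most one member in $NF$ is clearly respected. For any other fan $(\beta_1,\dots,\beta_m)$, choose $(\beta_1',\dots,\beta_m')$ as in (T2). Then $\widetilde f(\zeta_{\beta_i})=f(\zeta_{\beta_i'})$ for every $i$. Indeed, either $\beta_i\in NF$ and $\beta_i'\in F$, or $\beta_i\notin NF$, in which case $\beta_i'\notin F$ and both sides are trivial. As $f$ respects the relation of the second fan, $\widetilde f$ respects that of the first.

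We have defined an $N$-invariant homomorphism $\Pi\to Q$. It extends to $\Pi\rtimes N$ by sending $N$ to $1$.
\end{proof}

\begin{prop}\label{prop:visible-rf}
If $S$ is visible, then the preimage of $N_1$ in $A$ is residually $p$, and $A_X$ is separable in $A$ for every $X\subseteq S$.
\end{prop}

\begin{proof}
Let $g\neq 1$ belong to the preimage of $N_1$. If $g\notin P$, then $g$ survives in one of the $p$-groups $N_1/N_k$. If $g\in P$, then $\iota(g)\in\Pi\setminus R$, so $f(\iota(g))\neq 1$ for some homomorphism $f$ with finite support from $\Pi$ to a finite $p$-group $Q$. Let $F$ be a finite set which contains the support of $f$ and all the roots occurring in some word for $\iota(g)$. Proposition~\ref{prop:tractable} and Corollary~\ref{cor:extension} give $k$ and $\widetilde f:\Pi N_k\to Q$ with $\widetilde f(\iota(g))=f(\iota(g))\neq1$. The kernel of $\widetilde f$ is normal of $p$-power index in $\Pi N_k$, which is normal of $p$-power index in $\Pi N_1$. So the normal core of $\ker\widetilde f$ in $\Pi N_1$ has $p$-power index, and it does not contain $\iota(g)$. This proves the first claim.

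Now let $g\in A\setminus A_X$. By (R2), $W_X=\bigcap_k W_XN_k$, so we can suppose that the image of $g$ in $W$ lies in $W_X$. After multiplying $g$ by an element of $A_X$, we may further assume that $g\in P$. By Lemma~\ref{lem:parabolic} and visibility, $\iota(g)$ and $\rho_X(\iota(g))$ are distinct modulo $R$. Choose a homomorphism $f$, with finite support and finite target, which distinguishes them, and put $h=f\circ\rho_X$.

Take $F$ as above, and take $k$ so large that $F$ is tractable modulo $N_k$ and no root from $F\setminus\Phi_X$ lies in $\Lambda_X+p^k\Lambda$. Then the homomorphisms $\widetilde f$ and $\widetilde h$, given by Corollary~\ref{cor:extension}, agree on $\Pi(\Phi_X)$ and on $N_k$, but differ at $\iota(g)$. Let $A_k=\iota^{-1}(\Pi N_k)$ and
\[
U=\{a\in A_k \mid \widetilde f(\iota(a))=\widetilde h(\iota(a))\}.
\]
This is a finite index subgroup of $A$ containing $A_X\cap A_k$, and $g\in A_k\setminus U$. Therefore $gU\cap A_X=\emptyset$, as required.
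\end{proof}

\section{Establishing visibility using trees and free groups}\label{sec:visible}

\subsection{Reduction to subsets free of infinity}
Our first lemma adapts the argument of Boler and Evans \cite{BE} for amalgams along retracts.

\begin{lem}\label{lem:gluing}
Let $F_1,F_2\subseteq\Phi$ be full sets and let $F_0=F_1\cap F_2$. Suppose that every fan with at least two members in $F_1\cup F_2$ is contained in $F_1$ or in $F_2$. Then the natural map
\[
\ovl\Pi(F_1)*_{\ovl\Pi(F_0)}\ovl\Pi(F_2)\longrightarrow\ovl\Pi(F_1\cup F_2)
\]
is an isomorphism.
\end{lem}

\begin{proof}
Only injectivity needs proof. Consider a product $g=g_1\cdots g_l$, with $l\geqslant 2$, where $g_j\in\Pi(F_{i_j})\setminus\Pi(F_0)R$ and the indices $i_j$ alternate between $1$ and $2$. We have to show that $g\notin R$.

For each $j$, the elements $g_j$ and $\rho_{F_0}(g_j)$ are distinct modulo $R$. Choose a homomorphism $f$ with finite support from $\Pi$ to a finite $p$-group $Q$ which distinguishes all these pairs, and define
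\[
\varphi=(f,\,f\circ\rho_{F_0}):\Pi\to Q\times Q .
\]
Then $\varphi$ has finite support, it sends $\Pi(F_0)$ into the diagonal $\Delta$, and $\varphi(g_j)\notin\Delta$ for all $j$.

Let $D$ be the amalgamated product of two copies of $Q\times Q$ along $\Delta$. For $\beta\in F_i$, let $\psi(\zeta_\beta)$ be the element $\varphi(\zeta_\beta)$ of the $i$-th copy; this is unambiguous when $\beta\in F_0$. For $\beta\notin F_1\cup F_2$, let $\psi(\zeta_\beta)=1$. By the assumption on fans, this defines a homomorphism $\psi:\Pi\to D$, and its support is finite. The product $\psi(g_1)\cdots\psi(g_l)$ is reduced in $D$, so $\psi(g)\neq1$.

Finally, the maps $(a,b)\mapsto(a,b,b)$ and $(a,b)\mapsto(b,a,b)$ combine to give a homomorphism $D\to Q^3$ which is injective on both factors. Its kernel is free and has $p$-power index, so $D$ is residually $p$. Hence $g\notin R$.
\end{proof}

\begin{prop}\label{prop:reduction}
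If every irreducible subset of $S$ which is free of infinity is visible, then $S$ is visible.
\end{prop}

\begin{proof}
We argue by induction on $|S|$, so all proper subsets of $S$ may be assumed to be visible. Note that $\ker\ovl\iota\subseteq P$.

Suppose, first, that $S$ is free of infinity. We can assume that it is reducible, so that $A=A_{X_1}\times A_{X_2}$ for a non-trivial partition $S=X_1\sqcup X_2$. Any $g\in\ker\ovl\iota$ can be written as $g_1g_2$, with $g_i\in P\cap A_{X_i}$. Then $\iota(g_i)=\rho_{X_i}(\iota(g))\in R$, so $g_1=g_2=1$.

Now suppose that $m_{st}=\infty$ for some $s,t\in S$. Put $Y=S\setminus\{s\}$, $Z=S\setminus\{t\}$ and $X=Y\cap Z$. Then $A=A_Y*_{A_X}A_Z$ and $W=W_Y*_{W_X}W_Z$. The map $\ovl\iota$ factors as
\[
A\longrightarrow E=\ovl G_Y*_{\ovl G_X}\ovl G_Z\stackrel{\pi}{\longrightarrow}\ovl G .
\]
Applying \eqref{eq:preimage} to the visible sets $Y$ and $Z$, we see that the first map takes reduced products to reduced products, so it is injective. It remains to show that $\pi$ is injective.

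Let $T$ be the Bass--Serre tree of the above splitting of $W$. If $v$ is a vertex or an edge of $T$, corresponding to a coset $wW_J$ with $J\in\{X,Y,Z\}$, set $\Phi_v=w\Phi_J$. By (R1), a root $\beta$ belongs to $\Phi_v$ if and only if $v$ lies in the subtree $T_\beta$ fixed by $r_\beta$. For a subtree $T_0\subseteq T$, let $\Phi(T_0)$ be the union of the sets $\Phi_v$ over the vertices $v$ of $T_0$.

Suppose that two members $\beta,\gamma$ of a fan belong to $\Phi(T_0)$. The finite group $\langle r_\beta,r_\gamma\rangle$ fixes a vertex of $T$, so the subtrees $T_\beta$, $T_\gamma$ and $T_0$ intersect pairwise. Hence they have a common vertex $v$. As $\Phi_v$ is full, it contains the whole fan. In particular, $\Phi(T_0)$ is full.

If removing an edge $e$ splits $T_0$ into subtrees $T_1$ and $T_2$, the previous paragraph shows that Lemma~\ref{lem:gluing} applies to $\Phi(T_1)$ and $\Phi(T_2)$. Moreover, $\Phi(T_1)\cap\Phi(T_2)=\Phi_e$, because each $T_\beta$ is connected. By induction on the number of edges, for every finite subtree $T_0$ the group $\ovl\Pi(\Phi(T_0))$ is the tree product of the groups $\ovl\Pi(\Phi_v)$, $v\in T_0$, amalgamated along the groups $\ovl\Pi(\Phi_e)$.

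Let $E_0$ be the kernel of the natural retraction $E\to W$; it contains $\ker\pi$. The tree $T$ embeds in the Bass--Serre tree of $E$ as a strict fundamental domain for the action of $E_0$. The $E_0$-stabiliser of the vertex or edge $v=wW_J$ is $w\ovl\Pi(\Phi_J)w^{-1}$, which $\pi$ maps isomorphically onto $\ovl\Pi(\Phi_v)$. By \cite[Section~I.4]{Serre}, $E_0$ is the tree product of these stabilisers over $T$. Every element of $E_0$ lies in the product over some finite subtree, and we have just seen that $\pi$ is injective there. Thus $\ker\pi=\{1\}$.
\end{proof}

\subsection{Types $\mathsf A$ and $\widetilde{\mathsf A}$}
Here we use the basis-conjugating automorphisms through which welded braids act on free groups \cite{FRR}, together with a periodic version of them.

\begin{prop}\label{prop:typeA}
If $S$ has type $\mathsf A_{n-1}$, $n\geqslant2$, or $\widetilde{\mathsf A}_{n-1}$, $n\geqslant3$, then $S$ is visible.
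\end{prop}

\begin{proof}
Let $I=\{1,\dots,n\}$ in the first case and $I=\Z$ in the second. Below, the letter $a$ runs over $\{0\}$ in the first case and over $\Z$ in the second. The roots can be written as $\alpha_{ij}$, where $i,j\in I$ are distinct modulo $n$, with the identifications $\alpha_{i+an,j+an}=\alpha_{ij}$. The simple roots are the $\alpha_{i,i+1}$. The corresponding generator $s_i$ of $W$ acts on $I$ by interchanging $i+an$ and $i+1+an$ for all $a$, and $w\alpha_{ij}=\alpha_{w(i),w(j)}$. Up to reversal, the fans are
\[
(\alpha_{ij},\alpha_{kl}) \quad\text{and}\quad (\alpha_{ij},\alpha_{ik},\alpha_{jk}),
\]
where different letters denote indices that are distinct modulo $n$.

Let $\mathbb F$ be the free group with basis $\{x_i \mid i\in I\}$, on which $W$ acts by permuting the basis. Define $c_{ij}\in\Aut(\mathbb F)$ by
\[
c_{ij}(x_{j+an})=x_{i+an}\,x_{j+an}\,x_{i+an}^{-1} \quad\text{for all } a,
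\]
with the remaining basis elements fixed. For a fan of the first kind, $c_{ij}$ and $c_{kl}$ commute. For a fan of the second kind, both $c_{ij}c_{ik}c_{jk}$ and $c_{jk}c_{ik}c_{ij}$ act by
\[
x_j\mapsto x_ix_jx_i^{-1},\qquad x_k\mapsto x_ix_jx_kx_j^{-1}x_i^{-1}
\]
and by the shifts of these formulas by $an$, and both fix the other basis elements. Also, $wc_{ij}w^{-1}=c_{w(i),w(j)}$ for $w\in W$. So we obtain a homomorphism $\theta:G\to\Aut(\mathbb F)$ with $\theta(\zeta_{\alpha_{ij}})=c_{ij}$. The image of the $i$-th generator of $A$ under $\theta\circ\iota$ acts by
\begin{equation}\label{eq:Artin}
x_{i+an}\mapsto x_{i+an}\,x_{i+1+an}\,x_{i+an}^{-1},\qquad x_{i+1+an}\mapsto x_{i+an},
\end{equation}
and fixes the other basis elements.

We claim that $\theta\circ\iota$ is injective. In type $\mathsf A_{n-1}$ this is Artin's theorem \cite{Artin} that a braid group acts faithfully on the fundamental group of the punctured disc. In type $\widetilde{\mathsf A}_{n-1}$, take a disc with one puncture at its centre and $n$ punctures on a circle around the centre. By Kent and Peifer \cite{KP}, the half-twists along the $n$ arcs of this circle between consecutive punctures generate a copy of $A$ in $B_{n+1}$. With a base point on the boundary, the fundamental group is freely generated by the boundary loop $y$ and by loops $x_1,\dots,x_n$, where $x_i$ follows the boundary and then goes radially to encircle the $i$-th puncture. The elements $x_{i+an}=y^ax_iy^{-a}$ freely generate a copy of $\mathbb F$. For suitable orientations, the half-twists fix $y$ and act on $\mathbb F$ by \eqref{eq:Artin}. An element of $A$ acting trivially on $\mathbb F$ therefore acts trivially on the whole fundamental group, and Artin's theorem gives the claim.

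Now let $g\in P\setminus\{1\}$. Then $\theta(\iota(g))$ moves some basis element $x_l$. Choose a finite set $J\subseteq I$ containing $l$ and all the indices that occur in the image of $x_l$. Each $c_{ij}$ sends every basis element to a conjugate of itself, so it descends to the free group $\mathbb F_J$ obtained by killing the $x_k$ with $k\notin J$. This gives a homomorphism $\theta_J:\Pi\to\Aut(\mathbb F_J)$ with $\theta_J(\iota(g))\neq1$. Its support is finite, because $c_{ij}$ acts trivially on $\mathbb F_J$ unless $i+an,j+an\in J$ for some $a$.

The image of $\theta_J$ acts trivially on the abelianisation of $\mathbb F_J$. Hence it induces a $p$-group of automorphisms on every characteristic finite $p$-quotient of $\mathbb F_J$. Since these quotients separate the elements of $\mathbb F_J$, the element $\iota(g)$ acts non-trivially on one of them. Thus $\iota(g)\notin R$, and $S$ is visible.
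\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Artin}]
Fix a prime $p$. By Propositions~\ref{prop:typeA} and~\ref{prop:reduction}, the set $S$ is visible. Both conclusions now follow from Proposition~\ref{prop:visible-rf}.
\end{proof}

\begin{rem}
The assumption on the types was used only to apply Proposition~\ref{prop:typeA}. So Theorem~\ref{thm:Artin} extends to any other irreducible diagrams with labels $2$ and $3$ that are visible for every $p$. We do not know whether the diagrams of types $\mathsf D$ and $\mathsf E$ are visible.
\end{rem}

\section{A Coxeter group with a set of roots that is never tractable}\label{sec:example}
For arbitrary labels, one would define a fan to be a sequence of $m$ consecutive roots in a translate of $\Phi_{\{s,t\}}$, where $m=m_{st}<\infty$. With this definition Proposition~\ref{prop:tractable} fails, even in a group where \eqref{eq:Min} can always be arranged. This is why the other labels were treated by unfolding in Corollary~\ref{cor:FC}.

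\begin{ex}
Let $W$ be the Coxeter group of type $\widetilde{\mathsf C}_2$, generated by the reflections of the plane in the lines $x=j$, $y=j$ and $x\pm y=2j$, for $j\in\Z$. It is virtually abelian, so all its double cosets of subgroups are separable. By \cite[Proposition~3.1]{Min}, any two of its subgroups admit the control \eqref{eq:Min}.

Let $F$ consist of the eight roots whose walls pass through the origin, and suppose that $F$ is tractable modulo some finite index subgroup $N\lhd W$. A fan with two members in $F$ has length $4$ and is contained in $F$. So, by (T2), whenever two walls of $NF$ meet, there are walls of $NF$ in all four directions through their common point.

As $N$ contains a lattice of translations, we can choose two distinct horizontal walls of $NF$ at minimal distance. The wall $x=0$ meets them at two points. The diagonal walls of $NF$ through these points cross halfway between the two horizontal walls, so there is another horizontal wall of $NF$ at that height. This contradicts minimality. Thus $F$ is not tractable modulo any finite index normal subgroup of $W$.
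\end{ex}

\end{document}
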